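\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[nameinlink]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\term}[1]{\textit{\textbf{#1}}}
\newcommand{\trim}{\operatorname{trim}}
\newcommand{\E}{\mathbb{E}}
\let\emptyset\varnothing

\begin{document}

\title{Hiding the Minimum of a Completely Unimodal Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A function on the $n$-dimensional cube is completely unimodal if it has a unique local minimum on every face. Whether such a function can be minimized with polynomially many evaluations is a question that goes back to 1988. We show that it cannot: every randomized algorithm needs $n^{(1/6-o(1))\log_2 n}$ evaluations. With fewer, an algorithm cannot guess even one coordinate of the minimizer noticeably better than by tossing a coin. The recent superpolynomial lower bound of Balig\'acs, Disser, and Mosis concerns algorithms that observe only the directions of edges. Our bound allows the algorithm to observe numerical values, and it raises the constant in their exponent from about $0.023$ to $1/6$. The main tool is a formula that plants a hidden set of optimal vertices in a completely unimodal function while keeping the exact value of every vertex that carries a suitable certificate.

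\medskip
\noindent\textbf{Keywords:} Completely unimodal functions, abstract objective functions, local search, query complexity, unique sink orientations, strategy improvement
\end{abstract}

\newpage

\section{Introduction}

Local search is reliable when every local optimum is a global optimum. It need not be fast. Consider a function of $n$ binary variables that can be accessed only by evaluating it. Even if the function has a single local minimum, finding that minimum can take $2^{n/2-o(n)}$ evaluations (\citealt{aldous}). A natural response is to ask for more, namely that the local minimum remain unique after any subset of the variables has been fixed. Functions with this property are called \term{completely unimodal} (\citealt{hammer}; \citealt{hoke}). They include the generic linear objectives on any polytope that is combinatorially a cube, and they serve as a model of strategy improvement in games (\citealt{bv}).

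The stronger assumption helps a great deal. From any vertex, some decreasing path reaches the minimum in at most $n$ steps, and a randomized algorithm finds the minimum with $e^{O(\sqrt n)}$ evaluations (\citealt{kalai}; \citealt{msw}; \citealt{gartner}). Whether polynomially many evaluations suffice is a question that goes back to the papers that introduced the class; see also \citet{bsv}.

This paper answers the question in the negative. Our main result shows that every randomized algorithm needs
\[
n^{(1/6-o(1))\log_2 n}
\]
evaluations (\Cref{thm:main}). The hard functions take integer values with $O(n\log n)$ bits. An algorithm with a smaller budget learns essentially nothing about the minimizer. It also fails to find any of the $2^{n-o(n)}$ best vertices.

The closest result is the recent theorem of \citet{bdm}. They prove a lower bound of $n^{\Omega(\log n)}$ for algorithms that are told, at each queried vertex, only which neighbors are better. An algorithm that evaluates the function learns more. It can compare distant vertices, and it can read the digits of the values. A bound for the first model therefore does not imply a bound for the second. Hard instances are built by hiding one problem inside another, and the obvious ways of attaching numbers to an orientation, such as the rank of a vertex or the length of its longest path to the sink, depend on the hidden parts.

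We overcome this difficulty with a closed-form \term{planting} operation. We work with functions that attach to each vertex a face containing it, which we call its certificate. Any star-shaped set of vertices can then be made better than all other vertices, in such a way that the function stays completely unimodal and each vertex whose certificate misses the set keeps its exact value. We show that this property survives a recursive composition (\Cref{prop:gate}). A second result shows that the composition multiplies the number of evaluations needed to find a vertex whose certificate fixes few coordinates (\Cref{prop:amplify}). Applying it $\Theta(\log n)$ times gives the theorem.

We give three applications. The first is a better constant for acyclic unique sink orientations (\Cref{cor:auso}). The second rules out polynomial black-box algorithms for the local-global functions that arise in strategy improvement (\Cref{cor:clg}). The third shows that the problem stays superpolynomial when faces of dimension up to a constant multiple of $\log^4 n$ can be optimized at unit cost (\Cref{cor:faces}). Our bound is quasi-polynomial, and we do not close the gap to the upper bound $e^{O(\sqrt n)}$.

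\paragraph{Related Literature.}
Orienting each edge of the cube toward its better endpoint turns a completely unimodal function into an \term{acyclic unique sink orientation}. \citet{sw} introduced the model in which a query reveals the directions of the edges at one vertex. The best upper bound in this model is $e^{\sqrt{(2+o(1))n}}$ (\citealt{hz}). Superpolynomial lower bounds for particular algorithms were proved by \citet{matousek} and \citet{ms}. For arbitrary algorithms, \citet{ss} proved a deterministic bound of $\Omega(n^2/\log n)$, and \citet{bfhs} extended it to randomized algorithms. \citet{bdm} then obtained $\exp(\frac1{30}\ln^2 n)$, which is about $n^{0.023\log_2 n}$. These three general bounds are all stated for edge directions.

Our proof owes its outline to this work. Recursing inside a face into which all edges point is the idea of \citet{ss}. Creating such a face without disturbing earlier answers is the face surgery of \citet{bfhs} and the certification lemma of \citet{bdm}. From \citet{bdm} we also take the tree of random blocks with a tolerance, the routes of vertices through that tree, and the trade-off between the number of queries and the number of certified edges. What is new here is a planting operation that preserves values, given by a formula rather than by successive reorientations, together with an accounting that yields the constant $1/6$. The proof of \Cref{thm:main} uses no result from these papers. The descents defined below are a form of the corner peelings studied by \citet{ccmw}.

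\Cref{sec:model} sets up the model. \Cref{sec:main} states the theorem and sketches its proof. \Cref{sec:plant} develops the planting operation and the amplification step. \Cref{sec:app} contains the applications, and \Cref{sec:conclusion} concludes. \Cref{app:proofs} gives the proofs.

\section{Model}\label{sec:model}

\paragraph{Preliminaries.}
For a finite set $I$ of coordinates, let $Q^I=\{0,1\}^I$. For $x,y\in Q^I$, let
\[
D(x,y)=\{i\in I:x_i\ne y_i\},\qquad d(x,y)=|D(x,y)|.
\]
A \term{neighbor of $x$ toward $y$} is a vertex obtained from $x$ by flipping one coordinate in $D(x,y)$. For $W\subseteq I$, we write $x_W$ for the restriction of $x$ to $W$. The \term{face} through $x$ that fixes $W$ is
\[
[x]_W=\{y\in Q^I:y_W=x_W\}.
\]
Throughout, $\log$ denotes the logarithm to base $2$.

\paragraph{Complete Unimodality.}
An injective function $f:\{0,1\}^n\to\mathbb R$ is \term{completely unimodal} if, in every face, each vertex other than the minimizer of that face has a neighbor in the face with a smaller value.

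\paragraph{Algorithms.}
An algorithm adaptively chooses vertices $x$ and receives $f(x)$. It may randomize, and we count only evaluations. It knows the distribution from which $f$ is drawn.

\paragraph{Values versus Directions.}
The directions of the edges at a vertex can be computed from $n+1$ evaluations. There is no simulation in the other direction. Indeed, let $f$ be integer-valued with minimizer $x^\star$, and let $\langle x^\star\rangle<2^n$ be the integer whose binary digits are $x^\star$. The function $2^nf+\langle x^\star\rangle$ induces the same orientation as $f$, and a single evaluation reveals its minimizer.

\section{The Lower Bound}\label{sec:main}

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. For every sufficiently large $n$, there is a distribution over completely unimodal functions on $\{0,1\}^n$, with integer values of $O(n\log n)$ bits, such that every randomized algorithm making at most $n^{(1/6-\varepsilon)\log n}$ evaluations
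\begin{itemize}
\item[(i)] outputs one of the $2^{\,n-\lceil n^{4/5}\rceil}$ best vertices with probability at most $2^{-\log^2 n}$, and
\item[(ii)] guesses any given coordinate of the minimizer correctly with probability at most $\frac12+2^{-\log^2 n}$.
\end{itemize}
\end{theorem}

In particular, every randomized algorithm that minimizes all completely unimodal functions makes $n^{(1/6-o(1))\log n}$ evaluations in expectation on some function. The proof is in the appendix; we outline it next.

\subsection{Proof Sketch of \Cref{thm:main}}

\paragraph{Step 1.}
We equip each vertex $x$ with a set $W(x)$ of coordinates. It comes with a guarantee: planting a star-shaped set $Z$ does not change the value of $x$ unless $Z$ meets the face $[x]_{W(x)}$. If $W(x)$ is large and $Z$ is a small random set, this is unlikely. As long as an algorithm evaluates only vertices with large $W(x)$, it therefore learns nothing about $Z$. It remains to make vertices with small $W(x)$ hard to find.

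\paragraph{Step 2.}
Suppose this takes $q$ evaluations for some random function. We split the coordinates into random blocks and draw a random vertex $u$. We then plant the set of vertices that are close to $u$ on at least one block. A vertex in this set is passed to a fresh problem on the coordinates after its first close block. Repeating the construction to depth $M$ gives a tree of problems.

\paragraph{Step 3.}
Every block on which a vertex is not close to $u$ adds many coordinates to its certificate. Hence a vertex can have a small certificate only if it is passed down all $M$ levels. By Step 1, finding a way down one level takes $q$ evaluations, so $Mq$ are needed in total. Each such round costs a constant factor in the size of the certificates. We can thus afford $\Theta(\log n)$ rounds, each with $M=n^{\Omega(1)}$.

\section{Planting}\label{sec:plant}

Until the last step of the proof, values are \term{words}. A word is a finite sequence of nonnegative integers, padded with zeros and ordered lexicographically. If $r$ is an integer and $\gamma$ is a word, then $(r,\gamma)$ is the word that starts with $r$ and continues with $\gamma$.

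\subsection{Descents and Stars}

Let $Z\subseteq Y\subseteq Q^I$, and let $g$ assign a word to each vertex of $Y\setminus Z$. We put $g=-\infty$ on $Z$. We call $g$ a \term{descent from $Y$ to $Z$} if the following holds for all $x\in Y\setminus Z$ and $y\in Y\setminus\{x\}$:
\[
g(y)\le g(x)\quad\Longrightarrow\quad
\text{$x$ has a neighbor $x'\in Y$ toward $y$ with $g(x')<g(x)$.}
\]
A set $Z\subseteq Q^I$ is a \term{$v$-star} if setting any coordinate $i$ of a vertex of $Z$ to $v_i$ gives a vertex of $Z$. The empty set is a $v$-star for every $v$.

\begin{lemma}\label{lem:descent}
\leavevmode
\begin{itemize}
\item[(i)] If $Z\subseteq Y$ are $v$-stars, then $x\mapsto d(x,v)$ is a descent from $Y$ to $Z$.
\item[(ii)] Let $Y_0\subseteq\dots\subseteq Y_m$, and let $g_r$ be a descent from $Y_r$ to $Y_{r-1}$ for $r=1,\dots,m$. Then the function equal to $(r,g_r(x))$ on $Y_r\setminus Y_{r-1}$ is a descent from $Y_m$ to $Y_0$.
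\item[(iii)] If $g$ is a descent from $Q^I$ to $\emptyset$, then every injective $f$ satisfying $f(x)<f(y)$ whenever $g(x)<g(y)$ is completely unimodal.
\end{itemize}
\end{lemma}

We will need to pass between stars with different centers. For $u\in Q^I$ and $P\subseteq I$, the \term{shadow} $Z^{u,P}$ consists of all vertices obtained from a vertex of $Z$ by setting some (possibly none) of its coordinates $i\in P$ to $u_i$. The shadow grows with $Z$ and with $P$. It is closed under setting a coordinate $i\in P$ to $u_i$. When $x$ and $u$ are understood, we write
\[
\trim_P(W)=W\setminus\{i\in P:x_i=u_i\}.
\]

\begin{lemma}\label{lem:shadow}
\leavevmode
\begin{itemize}
\item[(i)] If $Z$ is a $v$-star, then so is $Z^{u,P}$.
\item[(ii)] The face $[x]_W$ meets $Z^{u,P}$ if and only if the face $[x]_{\trim_P(W)}$ meets $Z$.
\end{itemize}
\end{lemma}

\subsection{Schemes}

A \term{scheme} on $I$ specifies, for every $v\in Q^I$, every $v$-star $Z$, and every $x\notin Z$, a word $g_{v,Z}(x)$ and a set $W_{v,Z}(x)\subseteq I$. We call the face $[x]_{W_{v,Z}(x)}$ the \term{certificate} of $x$. We require four properties.
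\begin{itemize}
\item[(S1)] The function $g_{v,Z}$ is a descent from $Q^I$ to $Z$.
\item[(S2)] The certificate of $x$ misses $Z$.
\item[(S3)] If $Z'\supseteq Z$ is a $v$-star that misses $[x]_{W_{v,Z}(x)}$, then $g_{v,Z'}(x)=g_{v,Z}(x)$.
\item[(S4)] The functions $g_{v,\emptyset}$ and $W_{v,\emptyset}$ do not depend on $v$. We denote them by $g$ and $W$.
\end{itemize}
We think of $g_{v,Z}$ as the function $g$ with $Z$ planted in it. Property (S3) is the one that controls values. It also applies when something has already been planted, which is what makes a recursion possible.

The simplest example is the \term{distance scheme} with center $u$:
\begin{equation}\label{eq:base}
\big(g_{v,Z}(x),\,W_{v,Z}(x)\big)=
\begin{cases}
\big((1,d(x,v)),\ I\big)&\text{if }x\in Z^{u,I}\setminus Z,\\
\big((2,d(x,u)),\ D(x,u)\big)&\text{if }x\notin Z^{u,I}.
\end{cases}
\end{equation}

\subsection{Gates}

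A \term{gate} on $I$ is built from the following data:
\begin{itemize}
\item a center $u\in Q^I$ and a tolerance $t\ge0$;
\item an ordered partition of $I$ into nonempty blocks $C_1,\dots,C_k$, for which we write $P_j=C_1\cup\dots\cup C_j$ and $J_j=I\setminus P_j$, with $P_0=\emptyset$;
\item a scheme $A$ on $I$, and a scheme $B_j$ on $J_j$ for each $j=1,\dots,k$.
\end{itemize}
A vertex $x$ is \term{close} on a block $C$ if $|D(x,u)\cap C|\le t$. Let $T_j$ be the set of vertices that are close on at least one of $C_1,\dots,C_j$, with $T_0=\emptyset$. The set $T_j$ is a $u$-star, and membership in it depends only on the coordinates in $P_j$.

Given a $v$-star $Z$, let $Z_j=Z^{u,P_j}$ and define
\[
Y_{2j}=T_j\cup Z_j\quad(0\le j\le k),\qquad
Y_{2j-1}=T_{j-1}\cup Z_j\quad(1\le j\le k).
\]
Then $Z=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_{2k}\subseteq Q^I$. The gate treats the layers of this chain in three ways. Superscripts indicate the scheme to which $g$ and $W$ belong.

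\begin{itemize}
\item[(a)] If $x\in Y_{2j-1}\setminus Y_{2j-2}$, let $c_j$ equal $u$ on $P_{j-1}$ and $v$ elsewhere. Set
\[
g_{v,Z}(x)=\big(2j-1,\ d(x,c_j)\big),\qquad W_{v,Z}(x)=\trim_{P_{j-1}}(I).
\]
\item[(b)] If $x\in Y_{2j}\setminus Y_{2j-1}$, write $P=P_j$ and $J=J_j$. The slice $S=\{z\in Q^J:(x_P,z)\in Z_j\}$ is a $v_J$-star that does not contain $x_J$. Set
\[
g_{v,Z}(x)=\big(2j,\ d(x_P,u_P),\ g^{B_j}_{v_J,S}(x_J)\big),\qquad
W_{v,Z}(x)=\trim_{P}\big(P\cup W^{B_j}_{v_J,S}(x_J)\big).
\]
\item[(c)] If $x\notin Y_{2k}$, note that $Y_{2k}=T_k\cup Z^{u,I}$ is a $u$-star. Set
\[
g_{v,Z}(x)=\big(2k+1,\ g^A_{u,Y_{2k}}(x)\big),\qquad
W_{v,Z}(x)=\trim_I\big(W^A_{u,Y_{2k}}(x)\big).
\]
\end{itemize}

\begin{proposition}\label{prop:gate}
The distance scheme and every gate are schemes.
\end{proposition}

The odd layers move the center from $u$ to $v$ one block at a time. As a result, $B_j$ has to accommodate only the shadow of $Z$ on the blocks that are already fixed. When $Z=\emptyset$, the layers of type (a) are empty and the formulas simplify. For $x\in T_j\setminus T_{j-1}$,
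\begin{equation}\label{eq:child}
g(x)=\big(2j,\ d(x_{P_j},u_{P_j}),\ g^{B_j}(x_{J_j})\big),\qquad
W(x)=\big(D(x,u)\cap P_j\big)\cup W^{B_j}(x_{J_j}).
\end{equation}
For $x\notin T_k$,
\begin{equation}\label{eq:stay}
g(x)=\big(2k+1,\ g^A_{u,T_k}(x)\big),\qquad
W(x)=W^A_{u,T_k}(x)\cap D(x,u).
\end{equation}

\subsection{Amplification}

A random scheme is \term{$(q,p,w)$-hard} if every algorithm that evaluates $g$ at most $q$ times evaluates some $x$ with $|W(x)|<w$ with probability at most $p$. By averaging, it is enough to check this for deterministic algorithms.

\begin{proposition}\label{prop:amplify}
Let $a,s>0$ and $\eta\in(0,1)$, and let $q,b,M$ be positive integers with $b\le 2s$. Suppose that every set $I$ with $|I|\le n$ admits a $(q,p,a(|I|-s))$-hard random scheme. Then every such $I$ admits an $(Mq,p',a'(|I|-s'))$-hard random scheme, where
\[
a'=\frac{(1-\eta)a}{4},\qquad s'=2s+2Mb,\qquad
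p'=Mq\big(p+qn\,e^{-\eta^2ab/8}\big).
\]
\end{proposition}

One round divides $a$ by about $4$ and multiplies $s$ by about $2$. The constant in \Cref{thm:main} is $1/(2\log 8)$, where $8$ is the product of these two factors.

\section{Applications}\label{sec:app}

\subsection{Acyclic Unique Sink Orientations}

A query to the induced orientation costs $n+1$ evaluations. Hence \Cref{thm:main} strengthens the bound of \citet{bdm} in their own model.

\begin{corollary}\label{cor:auso}
Every randomized algorithm for finding the sink of an acyclic unique sink orientation of the $n$-cube makes $n^{(1/6-o(1))\log n}$ vertex queries in expectation on some instance.
\end{corollary}

\subsection{Strategy Improvement}

\citet{bv} study functions on a product of finite sets, one set for each position at which a player moves. Such a function is \term{recursively local-global} if, whenever each set is replaced by a nonempty subset, every local optimum is global. It is \term{completely local-global} if, in addition, the optima of each such restriction are connected by single-coordinate changes through optima. They give subexponential algorithms that rely on this structure. Both classes contain every completely unimodal function, so we obtain the following.

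\begin{corollary}\label{cor:clg}
No randomized algorithm optimizes all completely local-global functions, or all recursively local-global functions, with polynomially many evaluations. This holds even when there are two choices at each position.
\end{corollary}

The corollary limits what can be derived from the local-global property alone. It does not constrain algorithms that use the description of a game.

\subsection{Optimizing Small Faces at Unit Cost}

Many methods improve a small group of variables at a time. Suppose that one call returns the minimizer of a chosen face, together with its value.

\begin{corollary}\label{cor:faces}
Let $n$ be sufficiently large, and allow calls on faces of dimension at most $(\log^4 n)/1600$. Every randomized algorithm that minimizes each completely unimodal function with probability at least $2/3$ makes more than $n^{(\log n)/12}$ calls in the worst case.
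\end{corollary}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the absence of false local minima on every face does not make a function easy to minimize, even for an algorithm that sees its values. Two questions remain.

\paragraph{The Remaining Gap.}
The randomized complexity lies between $n^{(1/6-o(1))\log n}$ and $e^{O(\sqrt n)}$. Iterating \Cref{prop:amplify} cannot give more than $n^{O(\log n)}$, because only $O(\log n)$ rounds leave a nontrivial guarantee and each has $M\le n$. A bound of the form $e^{n^{\Omega(1)}}$ would need a different amplification step.

\paragraph{Exact Ranks.}
Our values use $O(n\log n)$ bits and leave large gaps. One could insist instead that $f$ be a bijection onto $\{1,\dots,2^n\}$, as in the numberings of \citet{hoke}. An evaluation would then reveal how many vertices are better than the queried one. Planting changes this count, so our argument does not cover that model.

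\begin{thebibliography}{99}

\bibitem[Aldous(1983)]{aldous}
Aldous, D. (1983): ``Minimization Algorithms and Random Walk on the $d$-Cube,'' \textit{Annals of Probability}, 11, 403--413.

\bibitem[Balig\'acs et~al.(2026)]{bdm}
Balig\'acs, J., Y. Disser, and N. Mosis (2026): ``Finding the Sink of an Acyclic Unique Sink Orientation Takes Superpolynomial Time,'' arXiv:2612.37748.

\bibitem[Batziou et~al.(2026)]{bfhs}
Batziou, E., J. Fearnley, A. Hollender, and R. Savani (2026): ``Finding the Sink Takes More Time: An Almost Cubic Lower Bound for Finding the Sink of a USO,'' arXiv:2612.31706.

\bibitem[Bj\"orklund et~al.(2002)]{bsv}
Bj\"orklund, H., S. Sandberg, and S. Vorobyov (2002): ``Optimization on Completely Unimodal Hypercubes,'' Technical report, Uppsala University.

\bibitem[Bj\"orklund and Vorobyov(2005)]{bv}
Bj\"orklund, H. and S. Vorobyov (2005): ``Combinatorial Structure and Randomized Subexponential Algorithms for Infinite Games,'' \textit{Theoretical Computer Science}, 349, 347--360.

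\bibitem[Chalopin et~al.(2022)]{ccmw}
Chalopin, J., V. Chepoi, S. Moran, and M. K. Warmuth (2022): ``Unlabeled Sample Compression Schemes and Corner Peelings for Ample and Maximum Classes,'' \textit{Journal of Computer and System Sciences}, 127, 1--28.

\bibitem[G\"artner(2002)]{gartner}
G\"artner, B. (2002): ``The Random-Facet Simplex Algorithm on Combinatorial Cubes,'' \textit{Random Structures \& Algorithms}, 20, 353--381.

\bibitem[Hammer et~al.(1988)]{hammer}
Hammer, P. L., B. Simeone, T. M. Liebling, and D. de Werra (1988): ``From Linear Separability to Unimodality: A Hierarchy of Pseudo-Boolean Functions,'' \textit{SIAM Journal on Discrete Mathematics}, 1, 174--184.

\bibitem[Hansen and Zwick(2026)]{hz}
Hansen, T. D. and U. Zwick (2026): ``An Improved Randomized Algorithm for Finding Sinks of Acyclic Unique Sink Orientations of the Binary Hypercube,'' arXiv:2610.22546.

\bibitem[Hoeffding(1963)]{hoeffding}
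Hoeffding, W. (1963): ``Probability Inequalities for Sums of Bounded Random Variables,'' \textit{Journal of the American Statistical Association}, 58, 13--30.

\bibitem[Kalai(1992)]{kalai}
Kalai, G. (1992): ``A Subexponential Randomized Simplex Algorithm,'' in \textit{Proceedings of the 24th ACM Symposium on Theory of Computing}, 475--482.

\bibitem[Matou\v{s}ek(1994)]{matousek}
Matou\v{s}ek, J. (1994): ``Lower Bounds for a Subexponential Optimization Algorithm,'' \textit{Random Structures \& Algorithms}, 5, 591--607.

\bibitem[Matou\v{s}ek et~al.(1996)]{msw}
Matou\v{s}ek, J., M. Sharir, and E. Welzl (1996): ``A Subexponential Bound for Linear Programming,'' \textit{Algorithmica}, 16, 498--516.

\bibitem[Matou\v{s}ek and Szab\'o(2006)]{ms}
Matou\v{s}ek, J. and T. Szab\'o (2006): ``Random Edge Can Be Exponential on Abstract Cubes,'' \textit{Advances in Mathematics}, 204, 262--277.

\bibitem[Schurr and Szab\'o(2004)]{ss}
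Schurr, I. and T. Szab\'o (2004): ``Finding the Sink Takes Some Time: An Almost Quadratic Lower Bound for Finding the Sink of Unique Sink Oriented Cubes,'' \textit{Discrete \& Computational Geometry}, 31, 627--642.

\bibitem[Szab\'o and Welzl(2001)]{sw}
Szab\'o, T. and E. Welzl (2001): ``Unique Sink Orientations of Cubes,'' in \textit{Proceedings of the 42nd IEEE Symposium on Foundations of Computer Science}, 547--555.

\bibitem[Williamson Hoke(1988)]{hoke}
Williamson Hoke, K. (1988): ``Completely Unimodal Numberings of a Simple Polytope,'' \textit{Discrete Applied Mathematics}, 20, 69--81.

\end{thebibliography}

\appendix

\section{Omitted Proofs}\label{app:proofs}

We use one standard fact about sampling. If $H$ is the number of marked items in a uniformly random $m$-element subset of a population in which a fraction $\pi$ is marked, then
\begin{equation}\label{eq:hyper}
\E[z^H]\le\big(1-\pi(1-z)\big)^m\le e^{-\pi m(1-z)}\qquad\text{for all }z\in(0,1].
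\end{equation}
This follows from Theorem 4 of \citet{hoeffding}, which states that the expectation of a continuous convex function of a sample sum is no larger without replacement than with replacement.

\subsection{Proof of \texorpdfstring{\Cref{lem:descent}}{Lemma 1}}

(i) Let $x\in Y\setminus Z$ and $y\in Y\setminus\{x\}$. If $y\in Z$, then $D(x,v)\not\subseteq D(y,v)$, since otherwise the star $Z$ would contain $x$. If $d(y,v)\le d(x,v)$, the same conclusion holds because $y\ne x$. Flip a coordinate of $x$ in $D(x,v)\setminus D(y,v)$. The result is a neighbor of $x$ toward $y$. It lies in the star $Y$ and is closer to $v$.

(ii) Call the combined function $g$. Let $x\in Y_r\setminus Y_{r-1}$, and let $y\ne x$ satisfy $g(y)\le g(x)$. Then either $y\in Y_{r-1}$, or $y\in Y_r\setminus Y_{r-1}$ and $g_r(y)\le g_r(x)$. In both cases, the descent $g_r$ provides a neighbor $x'\in Y_r$ toward $y$ that lies in $Y_{r-1}$ or satisfies $g_r(x')<g_r(x)$. Thus $g(x')<g(x)$.

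(iii) Let $y$ minimize $f$ on a face, and let $x\ne y$ lie in that face. Then $g(y)\le g(x)$, so $x$ has a neighbor $x'$ toward $y$ with $g(x')<g(x)$. This neighbor lies in the face, and $f(x')<f(x)$. \qed

\subsection{Proof of \texorpdfstring{\Cref{lem:shadow}}{Lemma 2}}

(i) Suppose that $y'$ is obtained from $y\in Z$ by setting the coordinates in $R\subseteq P$ to their values in $u$. Fix a coordinate $i$. Let $\hat y\in Z$ be $y$ with coordinate $i$ set to $v_i$. Setting the coordinates of $\hat y$ in $R\setminus\{i\}$ to their values in $u$ gives $y'$ with coordinate $i$ set to $v_i$. That vertex therefore lies in $Z^{u,P}$.

(ii) Suppose that $y'\in[x]_W$ is obtained from $y\in Z$ as above. For $i\in\trim_P(W)$, either $i\notin P$ or $y'_i=x_i\ne u_i$. In both cases $y_i=y'_i=x_i$, so $y\in[x]_{\trim_P(W)}$.

Conversely, let $y\in Z\cap[x]_{\trim_P(W)}$. Each $i\in W\setminus\trim_P(W)$ lies in $P$ and has $x_i=u_i$. Setting these coordinates of $y$ to their values in $u$ gives a vertex of $Z^{u,P}\cap[x]_W$. \qed

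\subsection{Proof of \texorpdfstring{\Cref{prop:gate}}{Proposition 1}}

\subsubsection{The Distance Scheme}

The sets $Z\subseteq Z^{u,I}$ are $v$-stars, and the sets $Z^{u,I}\subseteq Q^I$ are $u$-stars. Hence (S1) follows from \Cref{lem:descent}(i) and (ii). Property (S4) is immediate from \eqref{eq:base}.

Let $Z'\supseteq Z$ be a $v$-star. If $x\in Z^{u,I}\setminus Z$, then its certificate is $\{x\}$, which misses $Z$. If the certificate also misses $Z'$, then $x\in(Z')^{u,I}\setminus Z'$, and the value of $x$ is unchanged.

If $x\notin Z^{u,I}$, then its certificate fixes $D(x,u)=\trim_I(I)$. By \Cref{lem:shadow}(ii), the certificate misses $Z$. If it also misses $Z'$, the same lemma gives $x\notin(Z')^{u,I}$, and the value is again unchanged. This proves (S2) and (S3).

\subsubsection{Property (S1) for Gates}

By \Cref{lem:descent}(ii), it suffices to show that on each layer the formula, without its first entry, is a descent.

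\paragraph{Layers of type (a).}
The set $T_{j-1}$ is a $u$-star that depends only on $P_{j-1}$, so it is a $c_j$-star. The sets $Z_{j-1}$ and $Z_j$ are $v$-stars by \Cref{lem:shadow}(i). They are also closed under setting a coordinate $i\in P_{j-1}$ to $u_i$, so they are $c_j$-stars. Hence $Y_{2j-2}\subseteq Y_{2j-1}$ are $c_j$-stars, and \Cref{lem:descent}(i) applies.

\paragraph{Layers of type (b).}
Write $P=P_j$, $J=J_j$, $Y=Y_{2j}$, and $Y^-=Y_{2j-1}$. Both $Y$ and $Y^-$ are closed under setting a coordinate $i\in P$ to $u_i$. Let $\gamma$ be the formula in (b) without its first entry, with $\gamma=-\infty$ on $Y^-$.

Take $x\in Y\setminus Y^-$. Then $x\in T_j\setminus T_{j-1}$ and $x\notin Z_j$. Let $S$ be the slice of $Z_j$ at $x_P$. Since membership in $T_{j-1}$ and $T_j$ depends only on $P$, every vertex $(x_P,z)$ lies in $Y$, and it lies in $Y^-$ exactly when $z\in S$. Now take $y\in Y\setminus\{x\}$ with $\gamma(y)\le\gamma(x)$.

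Suppose first that some $i\in P$ has $x_i\ne u_i$ and $y_i=u_i$. Flipping coordinate $i$ of $x$ gives a neighbor in $Y$ toward $y$. It either lies in $Y^-$ or has a smaller first entry of $\gamma$, as required.

Otherwise, $x_P$ is obtained from $y_P$ by setting some coordinates to their values in $u$. There are two cases.
\begin{itemize}
\item If $y\in Y^-$, then $(x_P,y_J)\in Y^-$ by closure. Hence $y_J\in S$, and in particular $y_J\ne x_J$.
\item If $y\notin Y^-$, then $d(y_P,u_P)\le d(x_P,u_P)$, which forces $y_P=x_P$. Hence $y_J\ne x_J$ and $g^{B_j}_{v_J,S}(y_J)\le g^{B_j}_{v_J,S}(x_J)$.
\end{itemize}
In both cases, (S1) for $B_j$ provides a neighbor $z$ of $x_J$ toward $y_J$ that lies in $S$ or has a smaller value. Then $(x_P,z)\in Y$ is a neighbor of $x$ toward $y$, and $\gamma(x_P,z)<\gamma(x)$.

\paragraph{The layer of type (c).}
Here the claim is (S1) for $A$, applied to the $u$-star $Y_{2k}$.

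\subsubsection{Properties (S2)--(S4) for Gates}

Let $Z'\supseteq Z$ be a $v$-star, and use primes for the sets built from $Z'$. We treat the three types of layer in turn.

In case (a), the face $[x]_I=\{x\}$ misses $Z_{j-1}$. By \Cref{lem:shadow}(ii), the certificate of $x$ misses $Z$. If the certificate also misses $Z'$, the same lemma gives $x\notin Z'_{j-1}$. Moreover, $x\notin T_{j-1}$ and $x\in Z_j\subseteq Z'_j$. So $x$ lies in the same layer for $Z'$, and its value is unchanged.

In case (b), let $V=W^{B_j}_{v_J,S}(x_J)$. By (S2) for $B_j$, the face $[x]_{P\cup V}$ misses $Z_j$. By \Cref{lem:shadow}(ii), the certificate of $x$ misses $Z$. If the certificate also misses $Z'$, then $[x]_{P\cup V}$ misses $Z'_j$. In particular $x\notin Z'_j$, so $x$ lies in the same layer for $Z'$. Furthermore, $[x_J]_V$ misses the slice $S'\supseteq S$. By (S3) for $B_j$, the value of $x$ is unchanged.

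In case (c), let $V=W^A_{u,Y_{2k}}(x)$. By (S2) for $A$, the face $[x]_V$ misses both $T_k$ and $Z_k$. By \Cref{lem:shadow}(ii), the certificate of $x$ misses $Z$. If the certificate also misses $Z'$, then $[x]_V$ misses $Z'_k$, and hence it misses the $u$-star $Y'_{2k}\supseteq Y_{2k}$. So $x$ lies in the same layer for $Z'$. By (S3) for $A$, its value is unchanged.

This proves (S2) and (S3). Finally, suppose that $Z=\emptyset$. Then every $Z_j$ is empty, and (S4) for $B_j$ gives \eqref{eq:child} and \eqref{eq:stay}. Neither formula involves $v$, which proves (S4). \qed

\subsection{Proof of \texorpdfstring{\Cref{prop:amplify}}{Proposition 2}}

\subsubsection{The Construction}

Put $t=a'b$. We define a random scheme $\mathcal H(I,r)$ recursively. If $r=0$ or $|I|<2s$, it is the distance scheme with center $0$, and we call it a \term{leaf}. Otherwise it is a gate with tolerance $t$ and the following data.
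\begin{itemize}
\item The center $u$ is uniform on $Q^I$.
\item The blocks form a uniformly random ordered partition of $I$ into $k=\lfloor|I|/b\rfloor\ge1$ sets. The first $k-1$ sets have size $b$, and the last has size in $[b,2b)$.
\item The scheme $A$ is the $(q,p,a(|I|-s))$-hard random scheme on $I$.
\item The scheme $B_j$ is $\mathcal H(J_j,r-1)$.
\end{itemize}
All choices are independent given the coordinate sets on which they are made.

We show that $\mathcal H(I,M)$ has the required hardness. The recursion forms a tree in which $B_1,\dots,B_k$ are the children of a gate. The shape of this tree is deterministic. Each vertex $x$ has a \term{route} in it. The route starts at the root. At a gate, it moves to the child $B_j$ if the restriction of $x$ lies in $T_j\setminus T_{j-1}$, and it stops if the restriction lies outside $T_k$. It also stops at leaves.

\subsubsection{Short Routes Have Large Certificates}

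We claim that
\begin{equation}\label{eq:short}
|W(x)|\ge a'(|I|-s')\qquad\text{whenever the route of $x$ has fewer than $M$ moves.}
\end{equation}
By \eqref{eq:child}, the set $W(x)$ is a disjoint union of one contribution from each move and one from the last node of the route.

Consider a move to the child $B_j$. The vertex is not close on $C_1,\dots,C_{j-1}$, so the move contributes at least $(j-1)t$ coordinates. Since $|P_j|\le(j+1)b$, this is at least $a'(|P_j|-2b)$.

Now let $I'$ be the coordinate set of the last node. If this node is a leaf, then $|I'|<2s$, because its depth is less than $M$. Its contribution is then at least $0>a'(|I'|-2s)$.

Suppose instead that the last node is a gate. Write $x$ also for its restriction to $I'$, and let $V=W^A_{u,T_k}(x)$. By (S2), the vertex that equals $x$ on $V$ and $u$ elsewhere is not in $T_k$. Thus $V\cap D(x,u)$ has more than $t$ elements in every block. By \eqref{eq:stay}, the contribution is at least
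\[
kt\ge a'(|I'|-b)\ge a'(|I'|-2s).
\]

The sets $P_j$ along the route, together with $I'$, partition $I$. Adding the contributions gives $|W(x)|\ge a'(|I|-2Mb-2s)$, which is \eqref{eq:short}.

\subsubsection{Long Routes Are Hard to Find}

Fix a deterministic algorithm that makes at most $Mq$ queries. We run it against a simulated oracle that keeps a counter for each gate, initially zero. A gate is \term{open} when its counter equals $q$.

To answer a query $x$, the oracle starts at the root. At open gates and at leaves it follows the true definition of $g$. That is, it either writes the two entries given by \eqref{eq:child} and moves to a child, or it finishes with the true value. If it reaches a gate $\nu$ that is not open, it \term{charges} the query to $\nu$. It then increases the counter of $\nu$ by one and finishes the word with
\[
\big(2k+1,\ g^A(x)\big).
\]
Here $k$ and $A$ belong to $\nu$, and $x$ is restricted to the coordinates of $\nu$. We call the charged query \term{bad} if $[x]_{W^A(x)}$ meets the set $T_k$ of $\nu$.

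If a charged query is not bad, then $x\notin T_k$, so its true route stops at $\nu$. Moreover, (S3) and (S4) give $g^A_{u,T_k}(x)=g^A(x)$, so the simulated answer is the true one. Hence, when no query is bad, the simulated run coincides with the true run and the simulated routes are the true routes.

A simulated route with $M$ moves passes through $M$ open gates. This requires $Mq$ earlier queries, so it cannot occur. By \eqref{eq:short}, it remains to show that some query is bad with probability at most $p'$.

Fix a gate $\nu$ and condition on all random choices made outside the subtree rooted at $\nu$. These choices determine the coordinate set $I'$ of $\nu$. They also determine whether $\nu$ is ever charged, since the oracle does not consult the subtree before the first charge.

Until $\nu$ is open, the oracle uses $A$ only to answer the queries charged to $\nu$. During this time it does not use the center, the blocks, or the children of $\nu$. Thus the at most $q$ queries charged to $\nu$ are generated by a deterministic algorithm with access to $g^A$. Together with $A$, they are independent of the center and the blocks of $\nu$. By the hardness of $A$, with probability at least $1-p$ all of them satisfy
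\[
|W^A(x)|\ge a(|I'|-s)\ge a|I'|/2.
\]

Fix $A$, one such query $x$, and an index $j$. Let $X$ be the size of $W^A(x)\cap D(x,u)\cap C_j$. If the query is bad, then $X\le t$ for some $j$. The block $C_j$ is a uniformly random subset of $I'$ of a fixed size at least $b$. Each coordinate lies in $D(x,u)$ independently with probability $1/2$. Put $\mu=ab/4$, so that $t=(1-\eta)\mu$. By \eqref{eq:hyper},
\[
\E\big[(1-\eta)^X\big]=\E\big[(1-\eta/2)^{|W^A(x)\cap C_j|}\big]\le e^{-\eta\mu}.
\]
Markov's inequality then gives
\[
\Pr[X\le t]\le e^{-\eta\mu}(1-\eta)^{-(1-\eta)\mu}\le e^{-\eta^2\mu/2}=e^{-\eta^2ab/8}.
\]

There are at most $q$ charged queries and at most $n$ blocks. Hence the conditional probability that a bad query is charged to $\nu$ is at most $p+qn\,e^{-\eta^2ab/8}$, and it is zero if $\nu$ is never charged. At most $Mq$ gates are charged in any run. Summing over $\nu$ gives the bound $p'$. \qed

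\subsection{Proof of \texorpdfstring{\Cref{thm:main}}{Theorem 1}}

\subsubsection{Choice of Parameters}

Let $N=\log n$. For $\eta\in(0,1/10]$, put
\[
\alpha=\frac{1-\eta}{4},\qquad\sigma=2+\eta,\qquad\Lambda=\log\frac{\sigma}{\alpha}.
\]
Then $1<\log\sigma<\log(1/\alpha)$ and $\Lambda<3.3$. Since $\Lambda\to3$ as $\eta\to0$, we can fix $\eta$ so that $1/(2\Lambda)>1/6-\varepsilon$. Implicit constants below may depend on $\eta$, and $n$ is taken to be sufficiently large.

Let $h=\lfloor N/\Lambda\rfloor$. For $0\le j\le h$, define
\[
a_j=\frac{\alpha^j}{4},\qquad s_j=\frac{n}{2\sigma^{h-j}},\qquad
b_j=\Big\lceil\frac{8N^4}{\eta^2a_j}\Big\rceil,\qquad
M_j=\Big\lfloor\frac{\eta s_j}{2b_j}\Big\rfloor.
\]
Because $\sigma<1/\alpha$, we have
\begin{equation}\label{eq:room}
a_js_j\ge\frac{n\alpha^h}{8}\ge\frac{n^{(\log\sigma)/\Lambda}}{8}\ge\frac{n^{0.3}}{8}\ge n^{1/4}.
\end{equation}
It follows that $1\le M_j\le n$ and $\log M_j=\log(a_js_j)-O(\log N)$. Also, $b_j\le2s_j$ and $2s_j+2M_jb_j\le\sigma s_j$.

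Let $q_0=1$ and $q_{j+1}=M_jq_j$. Then $q_h\le2^{N^2}$, and
\begin{align*}
\log q_h&=\sum_{j=0}^{h-1}\Big(N-j\log\frac1\alpha-(h-j)\log\sigma\Big)-O(N\log N)\\
&=hN-\frac{\Lambda h^2}{2}-O(N\log N)=\frac{N^2}{2\Lambda}-O(N\log N).
\end{align*}
Hence $q_h\ge n^{(1/6-\varepsilon)\log n}+1$.

\subsubsection{Iteration}

Let $p_j=e^{-N^4}(2nq_h^2)^j$. We show by induction on $j\le h$ that every $I$ with $|I|\le n$ admits a $(q_j,p_j,a_j(|I|-s_j))$-hard random scheme.

For $j=0$, take the distance scheme with a uniformly random center $u$. If $|I|\le s_0$, there is nothing to prove. Otherwise, the single query $x$ is independent of $u$, and $|W(x)|=d(x,u)$. By Hoeffding's inequality, this is less than $|I|/4$ with probability at most $e^{-|I|/8}\le e^{-s_0/8}$. By \eqref{eq:room}, $s_0\ge n^{1/4}$, so this probability is at most $p_0$.

For the inductive step, apply \Cref{prop:amplify} with $a=a_j$, $s=s_j$, $b=b_j$, and $M=M_j$. It gives $a'=a_{j+1}$ and $s'\le s_{j+1}$, and
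\[
p'\le q_h\big(p_j+q_hn\,e^{-N^4}\big)\le p_{j+1}.
\]
This completes the induction.

Now take $I=\{1,\dots,n\}$ and $j=h$. Since $n-s_h=s_h$, inequality \eqref{eq:room} shows that we have a $(q_h,p_h,n^{1/4})$-hard random scheme. Moreover, $p_h=\exp(-N^4+O(N^3))$.

\subsubsection{Completion of the Proof}

Draw this scheme. Independently, draw a uniform vertex $v$ and a uniform set $K$ of $\ell=\lceil n^{4/5}\rceil$ coordinates. The face $Z=[v]_K$ is a $v$-star. Define
\[
G(x)=\begin{cases}
(1,\ d(x,v))&\text{if }x\in Z,\\
(2,\ g_{v,Z}(x))&\text{if }x\notin Z.
\end{cases}
\]
By (S1) and \Cref{lem:descent}(i) and (ii), $G$ is a descent from the whole cube to $\emptyset$. Its minimizer is $v$, and the $2^{n-\ell}$ vertices of $Z$ are the best ones.

We next turn words into integers. Every entry of every word in the construction is at most $2n+1$. In the recursive evaluation of a word, case (b) writes two entries and removes at least one coordinate. Case (c) writes one entry and passes to a scheme from the previous round. Case (a) and the distance scheme write two entries and stop. Thus $G(x)$ has at most $2n+h+3$ entries. Pad it with zeros to this length, append the $n$ bits of $x$, and read the result in base $2n+2$. This defines an injective function $f$ with integer values of $O(n\log n)$ bits. By \Cref{lem:descent}(iii), $f$ is completely unimodal.

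Fix an algorithm that makes at most $q_h-1$ evaluations. By averaging, we may assume that it is deterministic. If it outputs a vertex, we count that vertex as one more query. Consider the reference run in which each query $x$ is answered with the integer that encodes $(2,g(x))$ and $x$. This run and the scheme are independent of $(v,K)$.

With probability at least $1-p_h$, every query in the reference run has $|W(x)|\ge n^{1/4}$. The certificate of such a query meets $Z$ only if $x$ and $v$ agree on $W(x)\cap K$. By \eqref{eq:hyper}, this has probability
\[
\E\big[2^{-|W(x)\cap K|}\big]\le\exp\Big(-\frac{n^{1/4}\ell}{2n}\Big)\le\exp\big(-n^{1/20}/2\big).
\]
So all these certificates miss $Z$, except on an event of probability at most
\[
p_h+q_h\exp\big(-n^{1/20}/2\big)\le2^{-N^2}.
\]

Outside this event, no query lies in $Z$, and (S3) gives $g_{v,Z}(x)=g(x)$ at every query. The run on $f$ then coincides with the reference run. This proves part (i). In the reference run, a guess of a given coordinate of $v$ is correct with probability exactly $1/2$. This proves part (ii). \qed

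\subsection{Proof of \texorpdfstring{\Cref{cor:faces}}{Corollary 3}}

\citet{gartner} shows that the Random-Facet algorithm finds the sink of every $m$-dimensional acyclic unique sink orientation with at most $e^{2\sqrt m}$ vertex queries in expectation. Let $N=\log n$. A call on a face of dimension at most $N^4/1600$ can therefore be simulated with at most $(n+2)e^{N^2/20}$ evaluations in expectation.

Suppose that an algorithm makes at most $2^{N^2/12}$ calls and succeeds with probability at least $2/3$. Since $\frac1{12}+\frac{\log e}{20}<0.156$, its simulation makes at most $2^{0.16N^2}/3$ evaluations in expectation when $n$ is large. Stop the simulation after $2^{0.16N^2}$ evaluations. By Markov's inequality, it still finds the minimizer with probability at least $1/3$. This contradicts \Cref{thm:main}(i) with $\varepsilon=1/150$. \qed

\end{document}
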